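\documentclass{amsart}
\usepackage{amssymb}

\def\Z{\mathbf Z}
\def\N{\mathbf N}
\def\Q{\mathbf Q}
\def\str#1{\langle#1\rangle}
\def\eps{\varepsilon}

\newtheorem{Th}{Theorem}
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Claim}[Th]{Claim}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title[Arithmetic in free profinite and free pro-$p$ groups]{Interpreting arithmetic in \\ free profinite and free pro-$p$ groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20E18 (03B25, 03C60, 20F10)}

\begin{abstract}
Non-abelian free profinite and free pro-$p$ groups interpret second-order arithmetic, and so have hereditarily undecidable elementary theories; in finite rank even their positive theories are undecidable. The absolute Galois groups of $\Q$ and $\Q_p$ interpret second-order arithmetic as well.
\end{abstract}

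\maketitle

A.~Tarski asked whether non-abelian free groups are elementarily equivalent to one another, and whether their elementary theory is decidable. Both answers are affirmative (see \cite{KM,Sela} for the first and \cite{KM} for the second), and the positive theory was shown to be decidable much earlier by Makanin \cite{Mak}. The same two questions arise for free profinite and free pro-$p$ groups, regarded as abstract groups. In finite rank the first is settled: finitely generated profinite groups are elementarily equivalent only if they are isomorphic \cite{JL}. The second has, as far as we know, remained open. The closest work concerns first-order descriptions of $p$-adic analytic, linear and solvable profinite groups \cite{NST,Seg}, and profinite groups in a richer language with a sort for open subgroups \cite{MT}.

In this note we answer the second question in the negative. Every non-abelian free profinite or free pro-$p$ group interprets second-order arithmetic, so its theory is {\it hereditarily undecidable}: none of its subtheories is decidable. The proof also covers profinite completions of finitely generated large groups and the absolute Galois groups of number fields and $p$-adic fields (Theorem~\ref{main}). We then show that the analogue of Makanin's theorem fails too. In terms of finite groups, for each $n\ge2$ no algorithm decides whether a positive sentence holds in all $n$-generator finite groups, or in all $n$-generator finite $p$-groups (Theorem~\ref{positive}). This may be compared with the undecidability of the universal theories of finite groups \cite{Slob} and of finite nilpotent groups \cite{Khar}.

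The plan comes from Bardakov and Tolstykh \cite{BT}, who defined a copy of $\Z\wr\Z$ in Thompson's group $F$ by recovering its top group and its base from centralizers. We use the same two kinds of centralizers in the pro-$p$ completion $W$ of $\Z\wr\Z$. Here, however, $W$ is a quotient rather than a subgroup, and the obvious way to define a metabelian quotient is blocked, because the word $[[x_1,x_2],[x_3,x_4]]$ can have infinite width in a finitely generated pro-$p$ group \cite{Rom}. Instead we view the base of $W$ as a ring of power series and find a system of equations which evaluates a series at a variable point.

Throughout, $p$ is a prime, $q=p^2$, and $\N=\{0,1,\dots\}$. Subgroups of profinite groups are closed, homomorphisms are continuous, and generation is topological; see \cite{RZ} for the standard facts about these groups. Formulas are in the pure language of groups, and parameters are allowed in definitions and interpretations. We write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$; longer commutators are left-normed.

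Let $\Lambda=\Z_p[[T]]$ and $t=1+T$. The group $W$ is the set $\Z_p\times\Lambda$ with the multiplication
$$
(\lambda,f)(\mu,g)=(\lambda+\mu,\ ft^\mu+g).
$$
It is a pro-$p$ group generated by $(1,0)$ and $(0,1)$. For $\lambda\in\Z_p$ put
$$
s_\lambda=\frac{t^\lambda-1}{T}=\lambda+\binom\lambda2T+\cdots\in\Lambda .
$$
An element of $\Lambda$ can be evaluated at any point of $p\Z_p$. By the Weierstrass preparation theorem, a non-zero element has only finitely many zeros there.

\begin{Lem}\label{wreath}
{\em (i)} The centralizer of $(1,f)$ in $W$ is $\{(\mu,s_\mu f):\mu\in\Z_p\}$. If $f\ne0$, the centralizer of $(0,f)$ is the base $\{0\}\times\Lambda$.

{\em (ii)} All commutators $[x_1,x_2,x_3]$ of $W$ lie in the normal subgroup $\{0\}\times T^2\Lambda$. Modulo this subgroup, $[(\mu,g),(0,1)]$ is equal to $(0,-\mu T)$.

{\em (iii)} For each $\mu\in\Z_p$ the series $T-s_{q\mu}$ has a unique zero $\tau(\mu)$ in $q\Z_p$, and $\tau:\Z_p\to q\Z_p$ is a bijection.
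\end{Lem}

\begin{proof}
(i) The element $(\mu,g)$ commutes with $(1,f)$ if and only if $gT=f(t^\mu-1)$, and with $(0,f)$ if and only if $f(t^\mu-1)=0$. It remains to recall that $\Lambda$ is a domain.

(ii) The quotient of $W$ by $\{0\}\times T\Lambda$ is abelian, and $[(0,f),(\mu,g)]=(0,f(t^\mu-1))$. Both statements follow.

(iii) Let $\lambda\in q\Z_p$. The constant term of $T-s_\lambda$ is $-\lambda$, and its linear coefficient $1-\binom\lambda2$ is a unit, also when $p=2$. By Weierstrass preparation, $T-s_\lambda$ is a unit multiple of $T-\xi$ for some $\xi\in\lambda\Z_p$. Conversely, let $\xi\in q\Z_p$ be given. If $\xi=0$, then $\xi$ is a zero of $T-s_\lambda$ exactly when $\lambda=0$. If $\xi\ne0$, it is a zero exactly when $(1+\xi)^\lambda=1+\xi^2$, that is, when
$$
\lambda=\log(1+\xi^2)/\log(1+\xi).
$$
This number has the same valuation as $\xi$, so it lies in $q\Z_p$.
\end{proof}

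For $\lambda=0$ the next lemma is a form of Serre's well-known result on commutators in pro-$p$ groups \cite[Chapter 1]{DDMS}, and we prove it by the same method of successive approximation. It was also suggested by Jaikin-Zapirain's theorem \cite{Jai}, which links bounded width in pro-$p$ groups with $p$-adic analytic quotients.

\begin{Lem}\label{approx}
Let $P$ be a pro-$p$ group generated by $a$ and $b$, let $N$ be the normal closure of $b$ in $P$, and let $\lambda\in q\Z_p$. Then every element of $N$ has the form
$$
\Theta(y,u,\nu)=[y,a]\,(ay)^{-\lambda}a^\lambda\,[u,b]\,b^\nu
$$
with $y,u\in N$ and $\nu\in\Z_p$.
\end{Lem}

\begin{proof}
The image of $\Theta$ is compact, so we may assume that $P$ is finite. Put $N_1=N$ and $N_{i+1}=[N_i,P]N_i^p$. This series reaches $1$, and $N_i/N_{i+1}$ is a central subgroup of $P/N_{i+1}$ of exponent dividing $p$. In particular,
\begin{equation}\label{power}
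g\equiv h \pmod{N_i}\quad\Longrightarrow\quad g^p\equiv h^p\pmod{N_{i+1}}.
\end{equation}

We check that for all $i\ge1$
\begin{equation}\label{layers}
N_{i+1}=[N_i,P]\str{b^{p^i}}.
\end{equation}
For $i=1$ this holds because $N/[N,P]$ is generated by the image of $b$. Let $i>1$ and work modulo $[N_i,P]$. Then $N_i$ is central and, by induction, is generated by $b^{p^{i-1}}$ and the commutators $[m,g]$ with $m\in N_{i-1}$, $g\in P$. Since $m^p\in N_i$, we have $[m,g]^p\equiv[m^p,g]\equiv1$, and \eqref{layers} follows.

The commutator map $N_i\times P\to N_{i+1}/N_{i+2}$ has central values and is therefore a homomorphism in each argument. So, by \eqref{layers}, every element of $N_{i+1}$ is congruent modulo $N_{i+2}$ to
\begin{equation}\label{error}
[m,a][m',b]\,b^{kp^i}
\end{equation}
for some $m,m'\in N_i$ and $k\in\Z$. For such $m,m'$ and any $y,u\in N$ we have, modulo $N_{i+2}$,
$$
[my,a]\equiv[m,a][y,a],\qquad [m'u,b]\equiv[m',b][u,b],\qquad (amy)^{\lambda}\equiv(ay)^\lambda .
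$$
The last congruence comes from two applications of \eqref{power}, as $p^2$ divides $\lambda$. Hence
\begin{equation}\label{step}
\Theta(my,\,m'u,\,\nu+kp^i)\equiv\Theta(y,u,\nu)\,[m,a][m',b]\,b^{kp^i}\pmod{N_{i+2}}.
\end{equation}

Any $x\in N$ is congruent modulo $N_2$ to some $b^\nu=\Theta(1,1,\nu)$. By \eqref{error} and \eqref{step}, a solution of $\Theta=x$ modulo $N_{i+1}$ can be corrected to a solution modulo $N_{i+2}$. After finitely many steps we obtain an exact solution.
\end{proof}

Now let $G$ be a profinite group, $U$ an open normal subgroup of $G$, and $\pi:U\to W$ an epimorphism. We write
$$
\pi(x)=(\eps(x),f_x),
$$
so that $\eps:U\to\Z_p$ is a homomorphism. A Sylow pro-$p$ subgroup of $U$ maps onto $W$. We may therefore choose $a,b\in U$ which generate a pro-$p$ group $P$ and satisfy
$$
\pi(a)=(1,0),\qquad \pi(b)=(0,1).
$$
Let $N$ be the normal closure of $b$ in $P$. It contains the elements $e_0=b$, $e_{k+1}=[e_k,a]$, and $f_{e_k}=T^k$. Thus the homomorphism $x\mapsto f_x$ maps $N$ onto $\Lambda$.

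Suppose that $X$ is a compact definable subset of $G$ with $P\subseteq X\subseteq U$. If $U=G$, one can take $X=G$. Put
$$
C=\{z\in X:[z,a]=1\},\qquad
Y=\{[g,a][h,b]c:\ g,h,c\in X,\ [c,b]=1\}.
$$
These sets are compact and definable. Lemma~\ref{approx} with $\lambda=0$ and Lemma~\ref{wreath}(i) give
$$
N\subseteq Y\subseteq\ker\eps .
$$
Let $E(x,z)$ be the formula which says that $z\in C$ and that there are $y,u\in Y$ and $w\in X$ with
\begin{equation}\label{E}
[w,ay]=1,\qquad z^{-1}w\in Y,\qquad x=[y,a]\,w^{-q}z^q\,[u,b].
\end{equation}
It defines a compact subset of $G\times G$.

\begin{Prop}\label{eval}
{\em (i)} If $E(x,z)$ holds in $G$, then $x\in\ker\eps$ and $f_x$ vanishes at $\tau(\eps(z))$.

{\em (ii)} If $x\in N$, $\mu\in\Z_p$ and $\nu=f_x(\tau(\mu))$, then $E(xb^{-\nu},a^\mu)$ holds in $G$.
\end{Prop}

\begin{proof}
(i) Let $y,u,w$ be as in \eqref{E}, and put $\mu=\eps(z)=\eps(w)$. Since $\pi(ay)=(1,f_y)$, Lemma~\ref{wreath}(i) shows that
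$$
\pi(z^q)=(q\mu,0),\qquad \pi(w^q)=(q\mu,\,s_{q\mu}f_y).
$$
So $\pi(w^{-q}z^q)=(0,-s_{q\mu}f_y)$. Also $\pi([y,a])=(0,Tf_y)$, and $\pi([u,b])$ is trivial. Therefore $\pi(x)=(0,(T-s_{q\mu})f_y)$.

(ii) By Lemma~\ref{approx} with $\lambda=q\mu$, we have $x=\Theta(y,u,\nu')$ for some $y,u\in N$ and $\nu'\in\Z_p$. Put $z=a^\mu$ and $w=(ay)^\mu$. Then $z^{-1}w\in N$, and so $y,u,w$ witness $E(xb^{-\nu'},z)$. By (i), the series $f_x-\nu'$ vanishes at $\tau(\mu)$, whence $\nu'=\nu$.
\end{proof}

For instance, if $G=U=P$ is the free pro-$p$ group on $a,b$, then $\ker\pi$ is the set of those $x$ for which $E(x,z)$ holds for all $z\in C$. So this group interprets $W$. In general we shall manage without defining $\ker\pi$.

To go beyond free pro-$p$ groups we need a theorem of Nikolov and Segal, which depends on the classification of finite simple groups. A word $w$ is {\it $d$-locally finite} if every abstract $d$-generator group with the law $w=1$ is finite. For each $d$, every finite group satisfies a $d$-locally finite law \cite[\S1]{NS}. By a {\it value} of $w$ we mean a value of $w^{\pm1}$. Theorem 1.2 of \cite{NS} and compactness give the following.

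\medskip\noindent
(NS) {\it Let $w$ be $d$-locally finite or of the form $[x_1,\dots,x_k]$. There is $r=r(w,d)$ such that, in every $d$-generator profinite group $H$, each element of the closed subgroup $w(H)$ generated by the values of $w$ is a product of $r$ values of $w$.}
\medskip

By second-order arithmetic we mean the structure $(\N,\mathcal P(\N);+,\cdot,\in)$.

\begin{Prop}\label{interp}
Let $G$ be a profinite group with an open normal subgroup $U$ which maps onto $W$. Assume that either

{\em (a)} $G$ is finitely generated, or

{\em (b)} every abelian pro-$p$ subgroup of $G$ is procyclic.

\noindent Then $G$ interprets second-order arithmetic.
\end{Prop}

\begin{proof}
Choose $\pi,a,b$ as above. We first supply the set $X$.

\begin{Claim}\label{envelope}
For every $d$ there is a uniformly definable family of compact sets $X(g_1,\dots,g_d)$ such that
$$
\str{g_1,\dots,g_d}\subseteq X(g_1,\dots,g_d)\subseteq U
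$$
whenever $g_1,\dots,g_d\in U$.
\end{Claim}

\begin{proof}
Let $w$ be a $d$-locally finite law of $G/U$. Let $v_1,\dots,v_l$ be words representing all elements of the relatively free group of rank $d$ with this law. Define $X(g_1,\dots,g_d)$ to be the set of products of some $v_i(g_1,\dots,g_d)$ with $r(w,d)$ values of $w$ in $G$. This set is compact, and it lies in $U$ if the $g_j$ do. If $H=\str{g_1,\dots,g_d}$, then the elements $v_i(g_1,\dots,g_d)$ represent a finite dense subset of $H/w(H)$, hence all of it. Now (NS) gives the first inclusion.
\end{proof}

We take $X=X(a,b)$, so that $C$ and $E$ are defined.

\begin{Claim}\label{kernel}
There is a definable set $K$ such that an element $z$ of the centralizer $C_U(a)$ belongs to $K$ if and only if $\eps(z)=0$.
\end{Claim}

\begin{proof}
In case (a) the group $U$ is finitely generated. So $U$ is definable by Claim~\ref{envelope}, and its derived subgroup $U'$ is definable by (NS). The group $\ker\eps/U'$ is a subgroup of a finitely generated abelian profinite group, and is therefore generated by the images of finitely many elements $y_1=b,y_2,\dots,y_l$. Replacing $y_i$ by $y_ib$ when necessary, we may assume that no $y_i$ lies in $\ker\pi$. Then $\str{y_i}\le C_U(y_i)\le\ker\eps$ by Lemma~\ref{wreath}(i), and we can take
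$$
K=U'\,C_U(y_1)\cdots C_U(y_l)=\ker\eps .
$$

In case (b), let $w=[x_1,x_2,x_3]$. Let $K$ consist of those $z$ for which $[z,b]$ is a product of $r(w,2)$ values of $w$ with arguments in $X(z,b)$. If $z\in K\cap U$, these arguments lie in $U$, and $\eps(z)=0$ by Lemma~\ref{wreath}(ii).

Conversely, let $z\in C_U(a)$ and $\eps(z)=0$, and let $z_p\in\str z$ be the $p$-part of $z$. The abelian pro-$p$ group $\str{a,z_p}$ is procyclic and $\eps$ maps it onto $\Z_p$. Hence $\eps$ is injective on it, and $z_p=1$. Put $H=\str{z,b}$. In the nilpotent profinite group $H/w(H)$ the images of $z$ and $b$ have coprime orders, so they commute. Thus $[z,b]\in w(H)$, and $z\in K$ by (NS) and Claim~\ref{envelope}.
\end{proof}

As $\str a\subseteq C\subseteq C_U(a)$, the map $\eps:C\to\Z_p$ is onto. By Claim~\ref{kernel}, the relations $\eps(z)=\eps(z')$ and $\eps(z)+\eps(z')=\eps(z'')$ on $C$ are definable. So $G$ interprets $(\Z_p;+,0,1)$ together with the uniformly definable family of sets
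$$
S(x)=\{\eps(z): G\models E(x,z)\},\qquad x\in G .
$$

\begin{Claim}\label{sets}
Every $S(x)$ is closed, and every finite subset of $\Z_p$ has the form $S(x)$.
\end{Claim}

\begin{proof}
The set $S(x)$ is a continuous image of a compact set. Given a finite set $S\subseteq\Z_p$, choose $x\in N$ with $f_x=\prod_{\mu\in S}(T-\tau(\mu))$. Since $\tau$ is injective, Proposition~\ref{eval} shows that $S(x)=S$.
\end{proof}

We now adapt R.~Robinson's way of defining $\N$ in a polynomial ring \cite{Ro}; compare Delon's work on rings of power series \cite{Del}. Let $R(\mu,\nu)$ say that there is $x$ such that
$$
0\in S(x),\qquad -\mu\notin S(x),\qquad
\kappa+\mu\in S(x)\ \text{ for all }\kappa\in S(x)\setminus\{\nu\}.
$$
Then
\begin{equation}\label{multiples}
R(\mu,\nu)\iff \mu\ne0\ \text{ and }\ \nu\in\N\mu .
\end{equation}
Indeed, if $\mu\ne0$ and $\nu=k\mu$, take $S(x)=\{0,\mu,\dots,k\mu\}$. Conversely, let $x$ witness $R(\mu,\nu)$; clearly $\mu\ne0$. If $\nu\notin\N\mu$, then $S(x)$ contains $\N\mu$. Being closed, it contains $-\mu=\lim_j(p^j-1)\mu$, a contradiction.

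By \eqref{multiples}, the set $\N$ and divisibility on it are definable. Multiplication on $\N$ is then definable in the classical way \cite{JRo}: $m^2+m$ is the least common multiple of $m$ and $m+1$, and $2mk=(m+k)^2-m^2-k^2$.

It remains to code the subsets of $\N$. For $\nu\in\Z_p\setminus\Q$, $\mu\in\Z_p$ and $m\in\N$ we have
$$
\nu=m\mu\iff R(\mu,\nu)\ \text{ and }\ R(\mu+1,\nu+m).
$$
To see this, note that either side forces $\mu\notin\Q$, and that the equalities $\nu=i\mu$ and $\nu+m=j(\mu+1)$ with $i,j\in\N$ then give $i=j=m$. The coefficient of $p^j$ in the $p$-adic expansion of $\lambda$ equals $1$ if and only if $\lambda-k=p^{j+1}\mu$ for some $\mu\in\Z_p$ and some integer $k$ with $p^j\le k<2p^j$. Hence there is a uniformly definable family of sets $D(\lambda)\subseteq\N$, $\lambda\in\Z_p$, such that for $\lambda\notin\Q$
$$
D(\lambda)=\{j:\text{the coefficient of $p^{2j}$ in $\lambda$ is }1\}.
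$$
Whatever the digits in the even positions, those in the odd positions can be chosen to make $\lambda$ irrational. So every subset of $\N$ occurs in this family.
\end{proof}

An abstract group is called {\it large} if a subgroup of finite index maps onto a non-abelian free group.

\begin{Th}\label{main}
Each of the following groups interprets second-order arithmetic and has a hereditarily undecidable elementary theory:

{\em (i)} a non-abelian free profinite or free pro-$p$ group, of finite or infinite rank;

{\em (ii)} the profinite completion of a finitely generated large group;

{\em (iii)} the absolute Galois group of a finite extension of $\Q$ or of $\Q_p$.
\end{Th}

\begin{proof}
A structure which interprets $(\N;+,\cdot)$ with parameters has a hereditarily undecidable theory \cite{Ersh}, so we need only verify the hypotheses of Proposition~\ref{interp}. Open subgroups of a non-abelian free pro-$p$ group are again non-abelian and free, and hence map onto $W$. Passing to the normal core, we see that it suffices to check (a) or (b) and to find an open subgroup with a non-abelian free pro-$p$ quotient, for some $p$. These conditions are inherited by open subgroups.

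In (i) and (ii) the required quotient is evident. In (i) all pro-$p$ subgroups are free, so (b) holds; in (ii) we have (a).

In (iii) it is enough to treat $\Q_p$ and $\Q$. The absolute Galois group of $\Q_p$ is finitely generated. By Demushkin's theorem, the Galois group of the maximal pro-$p$ extension of $\Q_p(\zeta_q)$ has an even number $l\ge4$ of generators and the single defining relation
$$
x_1^q[x_1,x_2]\cdots[x_{l-1},x_l]=1
$$
(see \cite[Chapter VII]{NSW} for both facts). Killing $x_1,x_3,\dots,x_{l-1}$ leaves a free pro-$p$ group of rank $l/2$.

Every abelian subgroup of the absolute Galois group of $\Q$ is procyclic \cite{Gey}, which gives (b). Finally, the Galois group of the maximal pro-$3$ extension of $\Q(\zeta_3)$ unramified outside $3$ is a free pro-$3$ group of rank two \cite{Sha}, \cite[Chapter X]{NSW}.
\end{proof}

We turn to {\it positive} formulas, those built from equations by means of $\wedge,\vee,\forall,\exists$. The interpretation above uses negation, so a different source of undecidability is needed. We take it from Conway \cite{Con}, who proved that no algorithm solves the following problem: given a map $\phi$ of the positive integers into themselves such that $\phi(k)/k$ is periodic, and given $k_0\ge2$, decide whether some iterate of $\phi$ sends $k_0$ to $1$.

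\begin{Lem}\label{mahler}
There is no algorithm which decides whether a finite system of equations of the forms
\begin{equation}\label{system}
f=1,\qquad f=g+h,\qquad f=Tg,\qquad f(T)=g(T^k)\quad(k\ge1),
\end{equation}
where $f,g,h$ stand for unknowns, has a solution in $\Lambda$.
\end{Lem}

\begin{proof}
Given $\phi$ and $k_0$, we ask for a series $f=\sum c_kT^k\in\Lambda$ such that
\begin{equation}\label{orbit}
c_1=0,\qquad c_{k_0}=1,\qquad c_k=c_{\phi(k)}\ \text{ for all }k\ge2 .
\end{equation}
If the orbit of $k_0$ contains $1$, there is no such series. Otherwise there is one: put $c_k=1$ if $k\ge2$ and the orbit of $k$ avoids $1$, and $c_k=0$ for all other $k$. So it suffices to express \eqref{orbit} effectively by equations \eqref{system}, using extra unknowns.

The equation $h=h+h$ defines $0$, and $h(T)=h(T^2)$ defines the constant series. For $m,i\ge1$ there is a unique decomposition
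$$
f=\sum_{l<i}T^ld_l+\sum_{l<m}T^{i+l}h_l(T^m)
$$
with constants $d_l$ and series $h_l$, and it can be written as a system of the form \eqref{system}. In it, $d_l=c_l$, and $h_0$ is the series $f^{(m,i)}=\sum_{j\ge0}c_{mj+i}T^j$. Thus we can refer to any given coefficient of $f$ and to any given $f^{(m,i)}$.

Let $m$ be a period of $\phi(k)/k$. Then $\phi(mj+i)=m_ij+\phi(i)$ for all $j\ge0$, where $m_i=\phi(m+i)-\phi(i)$ is a positive integer. Hence the last condition in \eqref{orbit} amounts to the equations $f^{(m,i)}=f^{(m_i,\phi(i))}$ for $i=2,\dots,m+1$.
\end{proof}

Let $\widehat F_n$ and $F_n(p)$ be the free profinite and the free pro-$p$ group of finite rank $n$. Sentences in the next theorem have no parameters.

\begin{Th}\label{positive}
Let $n\ge2$. The positive theory of each of the following is undecidable:

{\em (i)} any $n$-generator profinite group which maps onto $F_n(p)$, in particular $\widehat F_n$ and $F_n(p)$;

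{\em (ii)} any class of $n$-generator finite groups which contains all $n$-generator finite $p$-groups.

\noindent This remains true for positive $\exists\forall\exists$-sentences with a single universal quantifier.
\end{Th}

\begin{proof}
To a system $\Sigma$ of the form \eqref{system} we attach a sentence $\sigma$. Take variables $a=a_1$, $b=a_2$, $a_3,\dots,a_n$. Define $Y$ and $E$ with $X$ equal to the whole group; they are then given by positive existential formulas involving $a$ and $b$. For $k=2,3$ let $\Gamma_k$ denote the set of products of $r([x_1,\dots,x_k],n)$ values of $[x_1,\dots,x_k]$. Consider the positive formulas
\begin{align*}
B:\quad&\forall g\,\exists h\ \bigvee_{0\le i_1,\dots,i_n<p} g\in a_1^{i_1}\cdots a_n^{i_n}h^p\,\Gamma_2,\\
L(g,z):\quad&\exists h_3\dots\exists h_n\ \ [g,b]\in[z,b][a_3,h_3]\cdots[a_n,h_n]\,\Gamma_3,\\
V(x,z,v):\quad&[v,b]=1\ \wedge\ E(xv^{-1},z),\\
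M_k(x,x'):\quad&\forall g\,\exists z,z',v,v'\ \bigl(L(g,z)\wedge V(e_k,z,v)\wedge V(e_1,z',v)\\
&\hspace{8em}{}\wedge V(x',z,v')\wedge V(x,z',v')\bigr).
\end{align*}
The intended meaning of $M_k(x,x')$ is $f_{x'}(T)=f_x(T^k)$. Introduce a variable $x_f$ for each unknown $f$ of $\Sigma$, and translate the four kinds of equations in \eqref{system} as
$$
M_1(b,x_f),\qquad M_1(x_gx_h,x_f),\qquad M_1([x_g,a],x_f),\qquad M_k(x_g,x_f).
$$
Let $\sigma$ say that there exist $a_1,\dots,a_n$ and elements $x_f\in Y$ satisfying $B$ and the translations of all equations of $\Sigma$. Since $\forall g$ distributes over conjunction, $\sigma$ is equivalent to a positive $\exists\forall\exists$-sentence with one universal quantifier, computable from $\Sigma$.

\begin{Claim}\label{complete}
If $\Sigma$ has a solution in $\Lambda$, then $\sigma$ holds in $\widehat F_n$.
\end{Claim}

\begin{proof}
The maximal pro-$p$ quotient of $G=U=\widehat F_n$ is $F_n(p)$. Lift a basis of it to elements $a_1,\dots,a_n$ of one Sylow pro-$p$ subgroup of $G$. Let $\pi:G\to W$ send $a$ to $(1,0)$, send $b$ to $(0,1)$, and kill $a_3,\dots,a_n$. We are then in the situation of Proposition~\ref{eval}. By (NS), $\Gamma_2$ and $\Gamma_3$ are the second and third terms of the lower central series of $G$. In particular $B$ holds, because the $a_i$ span the largest elementary abelian $p$-quotient of $G$.

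We show that $L(g,a^{\eps(g)})$ holds for every $g$. The nilpotent group $G/\Gamma_3$ is the direct product of its Sylow pro-$p$ subgroup, which is generated by the images of the $a_i$, and a subgroup which commutes with the image of $b$. Modulo commutators, the $p$-component of the image of $g$ is $a_1^{\mu_1}\cdots a_n^{\mu_n}$ with $\mu_i\in\Z_p$ and $\mu_1=\eps(g)$. Therefore
$$
[g,b]\equiv[a^{\mu_1},b][a_3,b^{\mu_3}]\cdots[a_n,b^{\mu_n}]\pmod{\Gamma_3},
$$
as required.

Next let $x,x'\in N$ satisfy $f_{x'}(T)=f_x(T^k)$. Given $g$, put $\mu=\eps(g)$ and $\xi=\tau(\mu)$, and use Lemma~\ref{wreath}(iii) to find $\mu'$ with $\tau(\mu')=\xi^k$. By Proposition~\ref{eval}(ii), the elements
$$
z=a^\mu,\qquad z'=a^{\mu'},\qquad v=b^{\xi^k},\qquad v'=b^{f_x(\xi^k)}
$$
satisfy the conjunction in $M_k(x,x')$. So $M_k(x,x')$ holds. To finish, represent the series of a solution of $\Sigma$ by elements of $N\subseteq Y$.
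\end{proof}

\begin{Claim}\label{sound}
If $\sigma$ holds in $F_n(p)$, then $\Sigma$ has a solution in $\Lambda$.
\end{Claim}

\begin{proof}
Take witnesses for the outer existential quantifiers. By $B$, the $a_i$ generate $F_n(p)$ modulo its Frattini subgroup, so they form a basis. Define $\pi$ on this basis as in the previous proof. In a free pro-$p$ group the centralizer of a basis element is generated by that element. Hence, by Proposition~\ref{eval}(i),
$$
V(x,z,v)\quad\Longrightarrow\quad v=b^\nu,\ \text{ where }\nu=f_x(\tau(\eps(z))).
$$
By Lemma~\ref{wreath}(ii), $L(g,z)$ implies $\eps(z)=\eps(g)$.

Suppose that $M_k(x,x')$ holds, and let $\xi=\tau(\mu)$ be any point of $q\Z_p$. Take the witnesses $z,z',v,v'$ for $g=a^\mu$. The two conditions on $v$ give $\tau(\eps(z'))=\xi^k$, and those on $v'$ then give $f_{x'}(\xi)=f_x(\xi^k)$. Thus $f_{x'}(T)-f_x(T^k)$ has infinitely many zeros, and so it is zero.

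For $x,x'\in Y\subseteq\ker\eps$ we have $f_{xx'}=f_x+f_{x'}$ and $f_{[x,a]}=Tf_x$, while $f_b=1$. It follows that the series attached to the witnesses $x_f$ solve $\Sigma$.
\end{proof}

Positive sentences pass to quotients. By Claims~\ref{complete} and \ref{sound}, $\sigma$ holds in a group as in (i) if and only if $\Sigma$ is solvable, and Lemma~\ref{mahler} applies.

The same argument proves (ii), once we know that a positive sentence true in all finite quotients of $F_n(p)$ is true in $F_n(p)$. In fact, the set defined by a positive formula in a profinite group is the intersection of the preimages of the sets which it defines in the finite quotients. This follows by induction on the formula. The preimages form a downward directed family of closed sets, so directedness takes care of $\vee$ and compactness of $\exists$; the other cases are immediate.
\end{proof}

For $F_n(p)$ with $n\ge2$ we also obtain the exact degree of the elementary theory. In the proof of Proposition~\ref{interp} one can here take $X=G$ and $K=\{1\}$. The only parameters are then $a$ and $b$, and the first two members of any basis will serve. Since $B$ defines the set of bases, the theory of second-order arithmetic is many-one reducible to that of $F_n(p)$. The converse reduction holds because $F_n(p)$ is the inverse limit of a computable sequence of finite groups.

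Our argument needs the universal quantifier and the bound on the number of generators in Theorem~\ref{positive}. It leaves open the decidability of systems of equations in $\widehat F_n$ and $F_n(p)$, and of the positive theory of all finite groups.

\end{document}
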